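\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\cP}{\mathcal P}\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}\newcommand{\cZ}{\mathcal Z}
\newcommand{\cF}{\mathcal F}\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}\newcommand{\h}{\mathsf h}
\newcommand{\X}[1]{X^{(#1)}}
\newcommand{\eps}{\epsilon}\newcommand{\bs}{\backslash}
\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}
\newcommand{\Hom}{\mathrm{Hom}}\newcommand{\ev}{\mathrm{ev}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
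\title[Theta Descent and Poles of Eisenstein Series]{Theta Descent and All Positive Poles of Eisenstein Series Attached to Cusp Forms of Symplectic Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\sigma$ be an irreducible cuspidal automorphic representation of a symplectic group over a number field and let $\chi$ be a character of order at most $2$. Jiang and Wu expressed the maximal pole of the Eisenstein series attached to $\chi\otimes\sigma$ through the lowest occurrence of theta lifts of $\sigma$. We determine every pole in the right half-plane, and every residual representation, through iterated lowest occurrences and the isotropy of certain spaces attached to them. There is no hypothesis on the field or on $\sigma$. The number of poles is unbounded, and a pole need not be a pole of any partial $L$-function $L^S(s,\sigma\times\chi)$.
\end{abstract}
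\maketitle

\section{Introduction}

Fix a symplectic space $X$ over a number field $F$, an irreducible cuspidal automorphic representation $\sigma$ of its isometry group $G(X)$, and a Hecke character $\chi$ with $\chi^2=1$. The datum $\chi\otimes\sigma$ defines Eisenstein series on the next larger symplectic group. Their poles in $\Re s>0$ form a finite set $\cP_1(\chi,\sigma)$, which is closely related to the factors $(\chi,b)$ of the Arthur parameter of $\sigma$.

Building on M\oe glin \cite{M1} and Ginzburg--Jiang--Soudry \cite{GJS}, Jiang and Wu \cite{JW} proved that the maximal element of this set is $\frac12(\dim X+2-\mathrm{LO}_{\psi,\chi}(\sigma))$. Here $\mathrm{LO}_{\psi,\chi}(\sigma)$ is the least even dimension of a quadratic space of character $\chi$ to which $\sigma$ has a non-zero theta lift. The analogues for other groups, collected in \cite{W}, also concern the maximal pole. Other Witt towers give no further positive poles, because at most one tower has a first occurrence of dimension $\le\dim X$. M\oe glin \cite{M3,M4} studied arbitrary poles, for more general inducing data, through Arthur packets. In \cite{M4}, under cohomological and regularity hypotheses at infinity, she gives a necessary condition in terms of one $L$-function and a sufficient condition in terms of another.

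The main result of this paper (Thm.~\ref{main}) determines the whole set. The lowest occurrence of $\sigma$ is cuspidal, so we may take its own lowest occurrence, allowing a sign twist, and continue. This gives spaces $X=\X0,\X1,\dots,\X r$ of alternating type and integers $s_0>\dots>s_{r-1}>0$, of which $s_0$ is the pole of Jiang and Wu. For $0<i<r$ there is a space $D_i$ with $\X{i-1}\perp\X{i+1}\cong\cH^{\dim\X i}\perp D_i$, where $\cH$ is the hyperbolic plane. We prove that
\[
\cP_1(\chi,\sigma)=\{s_0\}\cup\{s_i: 0<i<r,\ D_i\text{ is isotropic}\},
\]
and that each residual representation is an irreducible iterated theta lift. The same holds for even orthogonal groups. The proof does not use the endoscopic classification.

The new poles do occur. Prop.~\ref{two} exhibits one at which no partial $L$-function has a pole. This answers negatively a question raised in the introduction of \cite{JW}. Prop.~\ref{many}, the only statement that relies on \cite{A}, shows that the number of poles is unbounded.

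Several ideas come from earlier work. Iterating first occurrences with sign twists goes back to M\oe glin's study of quadratic unipotent representations; see \cite{M1}. Our comparison of intertwining operators across a dual pair adapts a construction of Ichino \cite{I} and Gan--Ichino \cite{GI} to arbitrary ranks and all places. The main difficulty is that the comparison map may have a kernel at the archimedean places. To show that the residues avoid it, we use the doubling method as in \cite{M1,JW}, the Hermitian forms of Li and He \cite{Li,He}, and an averaging device in the spirit of Gomez--Zhu \cite{GZ}.

Sec.~\ref{s2} recalls known results and defines the descent. Sec.~\ref{s3} deduces the main results from two local propositions. These are proved in Secs.~\ref{s4} and \ref{s5}, and a convergence estimate is left to Sec.~\ref{s6}.

\section{Notation and Known Results}\label{s2}

\subsection{Notation}
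A \emph{space} is a non-degenerate symplectic space or a non-degenerate quadratic space of even dimension. The zero space, of either type, counts as anisotropic. For a space $U$, let $G(U)$ be the full isometry group and $-U$ the space with the opposite form. Let $\chi_U$ be the discriminant character if $U$ is quadratic, and trivial otherwise. A \emph{sign character} of $G(U)$ is trivial if $U$ is symplectic. If $U$ is quadratic, it is $1$ or $\det$ locally, and globally it is $\det$ at an even number of places and $1$ elsewhere.

Put $U_1=U\perp\cH$, where $\cH$ has isotropic basis $e_U,e_U^*$ with $\la e_U^*,e_U\ra=1$. Sign characters extend to $G(U_1)$. Let $Q_U=(\mathrm{GL}_1\times G(U))N_U$ be the stabiliser of the line $Fe_U$, where $m(a)\in\mathrm{GL}_1$ multiplies $e_U$ by $a$. Let $w_U$ fix $U$, exchange the lines of $e_U$ and $e_U^*$, and send $e_U^*$ to $e_U$. The modulus character of $Q_U$ is $|a|^{2\rho_U}$, with $\rho_U=\frac12\dim U+1$ in the symplectic case and $\rho_U=\frac12\dim U$ in the quadratic case. For spaces of opposite types put
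\[
\kappa(U,V)=\rho_V-\tfrac12\dim U\in\Z,\qquad\text{so that}\quad\kappa(U,V)+\kappa(V,U)=1.
\]

Local representations are smooth. At archimedean places they are Fr\'echet of moderate growth, maps are continuous, tensor products are completed, coinvariants are Hausdorff and spans are closed. Automorphic forms and global sections are $K$-finite. We write $\doteq$ for equality up to a non-zero constant times an exponential function of $s$.

\subsection{Eisenstein Series and Their Poles}
For a representation $\pi$ of $G(U)$, put $I(s,\pi)=\mathrm{Ind}_{Q_U}^{G(U_1)}(\chi_V|\cdot|^s\otimes\pi)$ (normalised induction), where $V$ is the space paired with $U$. In our global dual pairs the quadratic member always has character $\chi$. So the inducing character is $\chi$ for symplectic $U$ and trivial for quadratic $U$. The intertwining operator $M_\pi(s):I(s,\pi)\to I(-s,\pi)$ is the continuation of $\int_{N_U}f(w_Ung)\,dn$.

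Cuspidal representations are always irreducible. For cuspidal $\pi$, let $\cP(\pi)$ be the set of poles in $\Re s>0$ of the Eisenstein series $E(f_s)$, for holomorphic sections $f_s$ of $I(s,\pi)$. Thus $\cP(\sigma)=\cP_1(\chi,\sigma)$. For the zero quadratic space, $M_\pi$ is entire and $\cP(\pi)=\emptyset$. We exclude the split binary quadratic space. It never arises in the descent below, since cusp forms of a non-trivial symplectic group have zero lift to it. Langlands' theory \cite{MW} gives the following.

\begin{itemize}
\item[(E1)] The constant term of $E(f_s)$ along $Q_U$ is $f_s+M_\pi(s)f_s$. In $\Re s>0$, the series $E$ and the operator $M_\pi$ have the same poles, all real and simple. The residues of $E$ are square-integrable, and they form a representation isomorphic to the image of the residue of $M_\pi$.
\item[(E2)] Suppose that the constant term of an automorphic form along $Q_U$ is a non-zero element of $I(-s,\pi)$ with $s>0$, and that its constant terms along the stabilisers of larger isotropic subspaces vanish. Then it is square-integrable and $s\in\cP(\pi)$.
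\end{itemize}

\subsection{First Occurrence and Theta Descent}
Fix an additive character $\psi$. Let $\omega_{U,V}=\omega_{V,U}$ be the Weil representation and $\h$ the action of the Heisenberg group of $U\otimes V$. In the mixed model $\omega_{U,V_1}=\cS(U)\otimes\omega_{U,V}$, write $\lambda_V(\phi)=\phi(0)$, so that $\phi(x)=\lambda_V(\h(x\otimes e_V^*)\phi)$. For $g\in G(U)$, $h\in G(V)$, and $n\in N_V$ with $n^{-1}e_V^*=e_V^*+y+be_V$, we have
\begin{equation}\label{weil}
\begin{gathered}
(g\phi)(x)=g(\phi(g^{-1}x)),\qquad (m(a)h\phi)(x)=\chi_U(a)|a|^{\dim U/2}h(\phi(ax)),\\
(n\phi)(x)=\psi(\tfrac12b\la x,x\ra)\h(x\otimes y)\phi(x),\qquad
\lambda_V(w_V\phi)\doteq\int_U\phi(x)\,dx.
\end{gathered}
\end{equation}
Also $\h(x'\otimes e_V)$ is multiplication by $\psi(\la x,x'\ra)$. We define $\lambda_U:\omega_{U_1,V}\to\omega_{U,V}$ in the same way.

As in \cite{JW}, the global lift $\theta^V_\psi(\pi)$ is defined without complex conjugation. Locally we put $\Theta^V(\pi)=(\omega_{U,V}\otimes\pi)_{G(U)}$. We use the following results, where $\pi$ is cuspidal in (T1)--(T3).

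\begin{itemize}
\item[(T1)] \cite{R} The constant term of a lift to $V\perp\cH^a$, along the stabiliser of an isotropic $a$-space, is the lift to $V$ obtained by evaluating at $0$ in the mixed model. So the first non-zero lift in a Witt tower is cuspidal and the later ones are not. The lift is non-zero once the Witt index reaches $\dim U$.
\item[(T2)] \cite{M2} A non-zero cuspidal lift $\theta_\psi^V(\pi)$ is irreducible, and its $\psi^{-1}$-lift to $U$ is $\pi$.
\item[(T3)] \cite{M1,GJS,JW} If $\cP(\pi)\ne\emptyset$, then $\pi\otimes\eps$ has a non-zero lift to a space $Z$ with $\kappa(Z,U)>0$, for some sign character $\eps$.
\item[(T4)] \cite{Ho,GT} Locally, for irreducible $\pi$, the representation $\Theta^V(\pi)$ has finite length, and it is zero or has a unique maximal proper submodule. Its irreducible quotient is the \emph{local theta lift}.
\item[(T5)] \cite[\S\S6--7]{SZ} Locally, suppose that $\chi_W=1$ and that a sign character $\eps$ of $G(U)$ is a quotient of $\omega_{U,W}$. Then either $\eps=1$ and $W$ is split, or $W$ has Witt index at least $\dim U$.
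\end{itemize}

\begin{lemma}\label{witt}
Suppose $\theta^V_\psi(\pi)\neq0$ and $\theta^Z_{\psi^{-1}}(\pi\otimes\eps)\ne0$. Then either $\eps=1$ and $V\perp Z$ is split, or $V\perp Z$ has Witt index at least $\dim U$.
\end{lemma}
\begin{proof}
At each place, $\pi_v^\vee$ is a quotient of $\omega_{U,V}$ and $\pi_v\otimes\eps_v$ is a quotient of $\omega_{U,Z}$. So $\eps_v$ is a quotient of $\omega_{U,V\perp Z}$. Apply (T5) at a place where $\eps_v\neq1$, or at a place where the anisotropic kernel of $V\perp Z$ stays anisotropic. The latter exists by Hasse--Minkowski.
\end{proof}

\begin{defn}
Let $\sigma$ be cuspidal on $G(X)$, with $X$ of either type. Put $(\X0,\sigma_0)=(X,\sigma)$. Suppose that, for some sign character $\eps_k$, the representation $\sigma_k\otimes\eps_k$ has a non-zero $\psi^{-1}$-lift to a space $Z$ with $\kappa(Z,\X k)>0$. Let $\X{k+1}$ be the first such space in its Witt tower, and put
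\[
\sigma_{k+1}=\theta_{\psi^{-1}}^{\X{k+1}}(\sigma_k\otimes\eps_k),\qquad s_k=\kappa(\X{k+1},\X k).
\]
If there is no such lift, stop and put $r=k$. We call this sequence the \emph{theta descent} of $\sigma$.
\end{defn}

The descent ends because the dimension drops at least every second step. It is unique: two different choices $(\eps,Z)$ and $(\eps',Z')$ would contradict Lemma~\ref{witt}, since $\dim(Z\perp-Z')\le4\rho_{\X k}-4$. For symplectic $X$ and $r>0$ we have $\dim\X1=\mathrm{LO}_{\psi,\chi}(\sigma)$.

Let $0<i<r$. By (T2), $\sigma_i$ has a cuspidal lift to $\X{i-1}$, a space of larger dimension than $\X{i+1}$. So (T1) excludes the first alternative in Lemma~\ref{witt}, and
\begin{equation}\label{D}
\X{i-1}\perp\X{i+1}\cong\cH^{\dim\X i}\perp D_i.
\end{equation}
There are two cases.
\begin{itemize}
\item $D_i$ is symplectic of dimension $2(s_{i-1}-s_i)-2$, and $\eps_i\ne1$.
\item $D_i$ is quadratic of dimension $2(s_{i-1}-s_i)+2$. It is non-split with trivial discriminant, so $\dim D_i\ge4$.
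\end{itemize}
In both cases $s_i\le s_{i-1}-1$, and equality forces $D_i$ to be anisotropic.

\section{Poles and Main Results}\label{s3}

\subsection{Statement of the Results}
\begin{thm}\label{main}
Let $F$ be a number field and let $\sigma$ be a cuspidal representation of $G(X)$, with $X$ of either type. If $r=0$, then $\cP(\sigma)=\emptyset$. If $r>0$, the following hold.
\begin{enumerate}
\item $\cP(\sigma)=\{s_0\}\cup\{s_i:0<i<r,\ D_i\text{ is isotropic}\}$.
\item The residual representation at $s_i\in\cP(\sigma)$ is irreducible. Its component at $v$ is obtained from $\sigma_{i+1,v}$ by successive local theta lifts to $\X i_1,\X{i-1}_1,\dots,\X0_1$, the lift to $\X k_1$ being followed by the twist by $\eps_{k,v}$.
\end{enumerate}
\end{thm}

\begin{cor}
For $0<i<r$, the integer $s_i$ is a pole if and only if $s_i\le s_{i-1}-2$ and, when $D_i$ is quadratic, $D_i$ is indefinite at every real place. Over a totally imaginary field the poles are therefore the $s_i$ with $s_i+1\notin\{s_0,\dots,s_{r-1}\}$. Over any number field, the number $p$ of poles satisfies $p(2p-1)\le\dim X+1$.
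\end{cor}
\begin{proof}
The criterion follows from Hasse--Minkowski. The poles are positive integers, no two of them consecutive, and $\sum_k(2s_k-1)\le\dim X+1$. This gives the bound.
\end{proof}

The condition at the real places is needed. For the trivial representation of a definite orthogonal group in $8$ variables over $\Q$, we have $s_0=4$, $s_1=1$ and $D_1=X$. So $1$ is not a pole.

\subsection{Transfer of Sections}
We first work over a local field, with zeta factor $\zeta$. Let $\pi$ and $\sigma$ be admissible representations of $G(U)$ and $G(V)$. Let $B:\omega_{U,V}\otimes\pi\to\sigma$ be $G(U)$-invariant and $G(V)$-equivariant, and put $\kappa=\kappa(U,V)$. For $\Phi\in\omega_{U_1,V_1}=\cS(U_1)\otimes\omega_{U_1,V}$, put
\[
\Phi^\circ(t)=\lambda_U(\Phi(te_U))\in\omega_{U,V},\qquad \cZ(\Phi,z)=\int\Phi^\circ(t)|t|^z\,d^\times t.
\]
By \eqref{weil}, $\Phi\mapsto\Phi^\circ$ is invariant under $N_U\times N_V$ and equivariant under $G(U)\times G(V)$. The elements $m(a)$ of $G(U_1)$ and $G(V_1)$ turn $\Phi^\circ(t)$ into
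\[
\chi_V(a)|a|^{\dim V/2}\Phi^\circ(t/a)\qquad\text{and}\qquad\chi_U(a)|a|^{1+\dim U/2}\Phi^\circ(at)
\]
respectively. Hence
\begin{equation}\label{T}
T_s(\Phi,f)(h)=\frac1{\zeta(z)}\int_{Q_U\bs G(U_1)}B(\cZ(gh\Phi,z),f(g))\,dg,\qquad z=1-\kappa-s,
\end{equation}
defines a $G(U_1)$-invariant, $G(V_1)$-equivariant map $T_s:\omega_{U_1,V_1}\otimes I(s,\pi)\to I(s,\sigma)$. It is entire in $s$ by Tate's theory. For $A\subset I(s,\pi)$, we write $TA$ for the span of all $T_s(\Phi,f)$ with $f\in A$.

\begin{prop}\label{transfer}
Let $\pi,\sigma$ be irreducible and $B\neq0$.
\begin{enumerate}
\item For $K$-finite $\Phi$ and $f$,
\[
M_\sigma(s)T_s(\Phi,f)\doteq\frac{\zeta(s+1-\kappa)}{\zeta(s+\kappa)}\,T_{-s}(\Phi,M_\pi(s)f).
\]
For normalised unramified data this is an equality, and $T_s$ sends the normalised spherical vectors to the normalised spherical vector.
\item If $\zeta(s+1-\kappa)\ne\infty$, then $T_{-s}(\cdot,f)\ne0$ for every $f\ne0$.
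\item If $\zeta(s+\kappa)\neq\infty$, then $T_s$ has dense image.
\end{enumerate}
\end{prop}

Let $Z$ be a space of type opposite to $U$, let $\eps$ be a sign character, and let $b:\omega_{U,Z}\to\pi\otimes\eps$ be a non-zero $G(U)$-map. The functions
\[
f_\phi(g)=\eps(g)\,b(\lambda_U(g\phi)),\qquad\phi\in\omega_{U_1,Z},
\]
span a non-zero submodule of $I(-\kappa(Z,U),\pi)$. We call it a \emph{theta submodule from $Z$}. Such submodules appear at two values of \eqref{T}.

At $z=0$, the normalised Tate integral is a non-zero multiple of $\Phi^\circ(0)$. So for $f\in I(1-\kappa,\pi)$,
\begin{equation}\label{bf}
T_{1-\kappa}(\Phi,f)(h)\doteq b_f(\lambda_V(h\Phi)),\qquad b_f(\phi)=\int_{Q_U\bs G(U_1)}B(\lambda_U(g\phi),f(g))\,dg,
\end{equation}
where $b_f:\omega_{U_1,V}\to\sigma$ is a $G(V)$-map. Thus, if $A\subset I(1-\kappa,\pi)$ and $TA\ne0$, then $TA$ contains a theta submodule from $U_1$.

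At $z=1$, the Tate integral is a multiple of $\int\Phi^\circ(t)\,dt$. This is evaluation at $0$ in the other mixed model $\cS(V_1)\otimes\omega_{U,V_1}$, followed by $\lambda_V$; see \eqref{pft}. So the image of $T_{-\kappa}$ lies in the span $R_B$ of the theta submodules from $U$ attached to the maps $B(\cdot,u)$, $u\in\pi$.

Now return to the descent. By (T2) and (T4), the global lift $\omega\otimes\sigma_{k+1}\to\sigma_k\otimes\eps_k$ is a product of non-zero local maps $B$. Let $T^k$ and $R_k\subset I(-s_k,\sigma_k)$ be the resulting $T$ and $R_B$, multiplied by $\eps_k$. We use the same symbols locally and for their restricted tensor products. Multiplication by a sign character commutes with the intertwining operator up to sign.

\begin{lemma}\label{top}
For $0\le k<r$, we have $s_k\in\cP(\sigma_k)$, and $R_k$ is irreducible.
\end{lemma}
\begin{proof}
By (T1), the lifts of $\sigma_{k+1}$ to $\X k_1$, twisted by $\eps_k$, have constant terms spanning $R_k$, and their constant terms for larger isotropic subspaces vanish. By (E2), $s_k$ is a pole and these lifts are square-integrable. So $R_k$ is semisimple. Each local component is, up to twist, a non-zero quotient of $\Theta(\sigma_{k+1,v})$, so it is irreducible by (T4).
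\end{proof}

\begin{prop}\label{survive}
Let $0<i<r$ and let $v$ be a place.
\begin{enumerate}
\item If $D_{i,v}$ is anisotropic, and either $D_i\neq0$ or $\eps_{i,v}\ne1$, then $T^{i-1}R_{i,v}=0$.
\item If $D_i$ is isotropic, then $T^0\cdots T^{i-1}R_{i,v}\neq0$.
\end{enumerate}
\end{prop}

Props.~\ref{transfer} and \ref{survive} are proved in Secs.~\ref{s4} and \ref{s5}.

\subsection{Proof of Theorem \ref{main}}
We prove the following claim by descending induction on $k$.

\medskip\noindent
\emph{In $\Re s>0$, the operator $M_{\sigma_k}$ is holomorphic away from $s_k,\dots,s_{r-1}$. For $k\le i<r$, its residue at $s_i$ has image $T^k\cdots T^{i-1}R_i$.}
\medskip

For $k=r$ this is (T3). Let $k<r$, and put $\pi=\sigma_{k+1}$, $U=\X{k+1}$ and $\kappa=s_k$. Multiplying the local identities of Prop.~\ref{transfer}(1) gives
\begin{equation}\label{global}
M_{\sigma_k}(s)T^k_s(\Phi,f_s)\doteq\frac{\xi(s+1-\kappa)}{\xi(s+\kappa)}\,T^k_{-s}(\Phi,M_\pi(s)f_s),
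\end{equation}
where $\xi$ is the completed zeta function of $F$. By Prop.~\ref{transfer}(3), near any point of $\Re s>0$, each $K$-isotypic part of $I(s,\sigma_k)$ has a holomorphic frame consisting of sections $T^k_s(\Phi,f_s)$. So the poles and residues of $M_{\sigma_k}$ are those of the right side of \eqref{global}.

In $\Re s>0$ the quotient of zeta functions has at most simple poles, at $\kappa$ and $\kappa-1$, and it has no zero at an integer. The claim therefore follows from the induction hypothesis, except at these two points.

\emph{The point $s=\kappa$.} Here $M_\pi$ is holomorphic. So the residue takes values in the image of $T^k_{-\kappa}$, which lies in $R_k$. By Lemma~\ref{top}, the image of the residue equals $R_k$.

\emph{The point $s=\kappa-1>0$, when it is not in $\cP(\pi)$.} Let $\theta$ be the $\psi$-lift to $U_1$ of $\bar u$, for $u\in\sigma_k\otimes\eps_k$, formed with a vector $\phi\in\omega_{U_1,\X k}$. By (T1), its constant term is an element $f'\in I(\kappa-1,\bar\pi)$, and
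\[
\la f',f\ra=\la b_f(\phi),\bar u\ra\qquad\text{for all }f\in I(1-\kappa,\pi).
\]
Since $\cP(\bar\pi)=\cP(\pi)$, the form $E(f')-\theta$ is defined. Its constant term is $M_{\bar\pi}(\kappa-1)f'$, which must vanish by (E2). By adjointness, $b_f=0$ for every $f$ in the image of $M_\pi(\kappa-1)$. By \eqref{bf}, the last factor of \eqref{global} vanishes at $\kappa-1$. So there is no pole. This agrees with the claim, as $\kappa-1$ is none of the $s_i$ by Lemma~\ref{top}.

\emph{The point $s=\kappa-1$, when it is in $\cP(\pi)$.} Now $s_{k+1}=\kappa-1$. Either $D_{k+1}=0$ and $\eps_{k+1}\ne1$, or $D_{k+1}$ is similar to the norm form of a quaternion division algebra. In both cases Prop.~\ref{survive}(1) gives $T^kR_{k+1,v}=0$ at two distinct places $v=v_1,v_2$.

Restrict $M_\pi$ to a finite-dimensional tensor product of sums of $K_v$-isotypic subspaces, large enough for the residue to be non-zero. There it is a product $M_{v_1}\otimes M_{v_2}\otimes M'$ of meromorphic operators, and its residue is the product of their leading Laurent coefficients. The residue takes values in $R_{k+1}$. So the leading coefficients of $M_{v_1}$ and $M_{v_2}$ are both killed by $T^k$. The right side of \eqref{global} thus has order at least $-1-1+2=0$. As $T^kR_{k+1}=0$, the claim is proved.

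If $D_i$ is anisotropic, Hasse--Minkowski or the condition $\eps_i\neq1$ provides a place as in Prop.~\ref{survive}(1). Part (1) of the theorem now follows from the claim and Prop.~\ref{survive}. By (E1), each $T^k\cdots T^{i-1}R_i$ is semisimple. Its local components are twists of quotients of $\Theta$ applied to those of the preceding one. Part (2) follows from Lemma~\ref{top} and (T4) by induction. \qed

\subsection{Representations with Several Poles}
Take $F=\Q$ and $\chi=1$. The unramified correspondence \cite{MVW} gives
\begin{equation}\label{L}
L^S(s,\sigma_k)=L^S(s,\sigma_{k+1})\prod_{|j|<s_k}\zeta^S(s+j).
\end{equation}

\begin{prop}\label{two}
There is a cuspidal representation $\sigma$ of $\mathrm{Sp}_{48}$ with $\cP_1(1,\sigma)=\{11,13\}$ such that $L^S(s,\sigma)$ vanishes at $s=11$ for every finite set $S$ containing $\infty$ and the ramified primes.
\end{prop}
\begin{proof}
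The theta series of $E_8^3$ and of the Leech lattice differ by $720\Delta$. So the representation of $\mathrm{SL}_2$ attached to $\Delta$ has a non-zero lift $\pi$ to a definite space $Y$ of dimension $24$. This lift is trivial at $\infty$ and unramified elsewhere. Let $\eps$ be $\det$ at $\infty,3,5,7$. By (T5) at $\infty$ and (T1), the first occurrence $\sigma$ of $\pi\otimes\eps$ is on $\mathrm{Sp}_{48}$. Its descent has dimensions $48,24,2$. So $s_0=13$, $s_1=11$, and $D_1$ is a symplectic plane. Thm.~\ref{main} gives the poles.

If $\sigma_p$ were unramified for some $p\in\{3,5,7\}$, then so would be $\pi_p\otimes\det$. It would then be isomorphic to $\pi_p$, and $\det$ would occur with $\mathrm{Sp}_4$, contrary to (T5). So $S$ contains these three primes, and $\zeta^S$ has a zero of order at least $3$ at $0$. By \eqref{L},
\[
L^S(s,\sigma)=L^S(s,\mathrm{Sym}^2\Delta)\prod_{|j|\le10}\zeta^S(s+j)\prod_{|j|\le12}\zeta^S(s+j).
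\]
At $s=11$ the other factors contribute only a double pole.
\end{proof}

\begin{prop}\label{many}
For every even $t>0$ there is a cuspidal representation $\sigma$ of a symplectic group over $\Q$ with $\cP_1(1,\sigma)\supset\{2,4,\dots,2t\}$.
\end{prop}
\begin{proof}
Call $2\kappa(U,V)-1$ the \emph{level} of a lift from $U$ to $V$. By a \emph{tower} we mean a Witt tower of trivial discriminant if $U$ is symplectic, and a choice of sign twist otherwise. We use three facts.
\begin{itemize}
\item[(a)] \cite{SZ} Over $\Q_p$, the levels of first occurrence in the two towers add up to $2$. Over $\R$, some tower has a non-zero lift of level $1$.
\item[(b)] \cite[Thms.~4.1, 4.3]{AG} A discrete series over $\Q_p$ has a non-zero lift of level $-l<0$ exactly when its parameter contains $S_1,S_3,\dots,S_l$ with alternating signs. The lift is the discrete series obtained by deleting $S_l$. Here $S_l$ is the irreducible representation of $\mathrm{SL}_2(\C)$ of dimension $l$.
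\item[(c)] \cite[Thms.~1.2, 1.3]{GQT} Let $\pi$ be cuspidal on $G(U)$, with $\kappa(U,V)>0$ and $\dim V\le2\dim U-2$. Suppose that all local lifts to $V$ are non-zero, the earlier global lifts vanish, and $L(s,\pi)$ has no zero at $\kappa(U,V)$. Then the lift to $V$ is non-zero, possibly after changing $V$ at $\infty$.
\end{itemize}

For $0\le k<t$ put $s_k=2(t-k)$ and $b_k=2s_k-1$. Take $\X t$ symplectic of large dimension. This fixes the types and dimensions of $\X0,\dots,\X{t-1}$. Choose distinct primes $p_0,\dots,p_{t-1}$. At $p_k$, take a discrete series for a space of the type and dimension of $\X{k+1}$, whose parameter contains $S_1,S_3,\dots,S_{b_k-2}$ with alternating signs and does not contain $S_{b_k}$. By (a) and (b), it first occurs at level $b_k$ in one of the towers. By (b), it has successive non-zero lifts of levels $-b_{k+1},\dots,-b_{t-1}$, ending in a discrete series of $G(\X t)(\Q_{p_k})$.

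By \cite{C}, there is a cuspidal $\sigma_t$ with these $t$ components and with a discrete series of very regular infinitesimal character at $\infty$. The regularity forces its Arthur parameter \cite{A} to be generic. So $L^S(s,\sigma_t)$ converges absolutely for $\Re s>1$, and the Satake exponents of $\sigma_t$ are less than $\frac12$.

Suppose that $\sigma_{k+1}$ has been constructed, up to a sign twist. At $p_k$ choose the tower with first occurrence at level $b_k$. At $p_l$ with $l<k$, follow the local chain built above. Elsewhere choose, by (a), a tower with a non-zero lift of level $b_k$, unramified at almost all places. At a further unramified prime both towers will do. Otherwise (a) and \cite{Ku} would produce a Satake exponent $s_k-1$, which \eqref{L} excludes. Adjusting the choice at that prime, we make the local towers come from a global one.

By \eqref{L}, the Euler product $L^S(s,\sigma_{k+1})$ converges at $s_k$, and local $L$-factors have no zeros. So (c) gives a non-zero lift $\sigma_k$ of level $b_k$. It is cuspidal because of the choice at $p_k$.

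The descent of $\sigma_0$ begins with $\sigma_0,\dots,\sigma_t$. For $0<i<t$, the space $D_i$ is a symplectic plane or a quadratic space of dimension $6$ and trivial discriminant. Both are isotropic, so Thm.~\ref{main} applies.
\end{proof}

\section{Computation of Intertwining Integrals}\label{s4}
From now on $F$ is a local field.

\subsection{Proof of Proposition \ref{transfer}}
Write a vector of $\omega_{U_1,V_1}$ as $\Phi(x;y)$, with $x\in U_1$ and $y\in V$, in the model $\cS(U_1)\otimes\cS(V)\otimes\omega_{U,V}$. Write it as $\hat\Phi(y';u)$, with $y'\in V_1$ and $u\in U$, when the roles of $U$ and $V$ are exchanged. Define $\hat\Phi^\circ$ and $\hat\cZ$ from the second model. We claim that, for $\Re s\gg0$,
\begin{equation}\label{key}
\int_{N_U}\cZ(w_Un\Phi,s+1-\kappa)\,dn\doteq\int_{N_V}\hat\cZ(w_Vn\Phi,s+\kappa)\,dn.
\end{equation}
At an archimedean place, we apply a continuous functional to both sides. The integrals below then converge absolutely, because $\h$ has polynomial growth. At a finite place, we read them as Laurent series in $q^{-s}$. Each coefficient is then an integral over a compact set.

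The claim is symmetric in $U$ and $V$, so assume that $U$ is symplectic. The two models differ by a Fourier transform in one variable:
\begin{equation}\label{pft}
\hat\Phi(te_V^*+y+be_V;u)=\int_F\Phi(te_U^*+u+ae_U;y)\,\psi(-ab)\,da.
\end{equation}
By \eqref{weil}, the two sides of \eqref{key} are, up to non-zero constants,
\begin{gather*}
\int|t|^{s+1-\kappa}\,\psi(\tfrac12a\la y,y\ra)\,\h(u\otimes y)\,\Phi\bigl(t(e_U^*+u+ae_U);y\bigr)\,da\,du\,dy\,d^\times t,\\
\int|t|^{s+\kappa}\,\h(u\otimes y)\,\hat\Phi\bigl(t(e_V^*+y-\tfrac12\la y,y\ra e_V);u\bigr)\,du\,dy\,d^\times t.
\end{gather*}
Replace $(a,u)$ by $(a/t,u/t)$ in the first. Replace $y$ by $y/t$ in the second and insert \eqref{pft}. Since $2\kappa=\dim V-\dim U$, both become
\[
\int|t|^{s-\kappa-\dim U}\,\psi\Bigl(\frac{a\la y,y\ra}{2t}\Bigr)\,\h\Bigl(\frac{u\otimes y}t\Bigr)\,\Phi(te_U^*+u+ae_U;y)\,da\,du\,dy\,d^\times t.
\]
This proves \eqref{key}.

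By \eqref{pft}, $\hat\Phi^\circ$ is the Fourier transform of $\Phi^\circ$. Tate's functional equation gives
\begin{equation}\label{tate}
\zeta(1-\kappa-s)^{-1}\cZ(\Phi,1-\kappa-s)\doteq\zeta(s+\kappa)^{-1}\hat\cZ(\Phi,s+\kappa).
\end{equation}
Insert \eqref{tate} in \eqref{T}, apply $M_\sigma(s)$, and use \eqref{key}. This gives
\[
M_\sigma(s)T_s(\Phi,f)(h)\doteq\frac1{\zeta(s+\kappa)}\int_{(\mathrm{GL}_1\times G(U))\bs G(U_1)}B\bigl(\cZ(w_Ugh\Phi,s+1-\kappa),f(g)\bigr)\,dg.
\]
The substitution $g\mapsto w_U^{-1}g$ moves the intertwining integral onto $f$, and (1) follows. For unramified data all implied constants are $1$, and $\Phi^\circ$ is the spherical vector times the characteristic function of the ring of integers.

For (2), take $\Phi=\phi_1\otimes\phi_2$ with $\phi_1\in C_c^\infty(U_1\setminus\{0\})$ and $\phi_2\in\omega_{U_1,V}$. Up to a non-zero constant, $T_{-s}(\Phi,f)(1)$ equals
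\[
\int_K\int_{F^\times}\phi_1(tk^{-1}e_U)\,|t|^{s+1-\kappa}\,B(\lambda_U(k\phi_2),f(k))\,d^\times t\,dk.
\]
This integrates $\phi_1$ over the non-zero isotropic vectors against a continuous density. Since $B(\cdot,u)\ne0$ for $u\neq0$, the density is non-zero for some $\phi_2$. This proves (2).

For (3), suppose that $f'\in I(-s,\sigma^\vee)$ annihilates the image of $T_s$. By \eqref{tate}, $f'$ is then killed by the map $T_{-s}$ attached to the transpose $\omega_{U,V}\otimes\sigma^\vee\to\pi^\vee$ of $B$. As $1-\kappa(V,U)=\kappa$, part (2) gives $f'=0$. \qed

\subsection{Vanishing, and the Finite Places}
We prove Prop.~\ref{survive}(1). Put $U=\X i$ and $W=\X{i-1}_1\perp\X{i+1}$. The map $\Phi\otimes\phi\mapsto T^{i-1}(\Phi,f_\phi)$ on $\omega_{U_1,W}$ transforms by $\eps_{i,v}$ under $G(U_1)$. The Witt index of $W_v$ is $\dim U+1<\dim U_1$, and either $W_v$ is non-split or $\eps_{i,v}\ne1$. So the map is zero by (T5).

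If $D_i$ is isotropic, then $s_i+1-s_k$ is a negative integer for all $k<i$. At a finite place this is not a pole of $\zeta$. So Prop.~\ref{survive}(2) follows there from Prop.~\ref{transfer}(2).

\section{Non-vanishing at the Archimedean Places}\label{s5}
Let $F=\R$ and $d=2$, or let $F=\C$ and $d=1$. The poles of $\zeta$ are the points $-j$ with $j\in d\Z_{\ge0}$.

\subsection{Shifting the Parameter}
For $j\in d\Z_{\ge0}$, let $\cF_j$ be the space of polynomials $p$ on the real vector space $U_1$ such that $p(tx)=|t|^jp(x)$. We use the same symbol for every space $U$. The rule $(pf)(g)=p(g^{-1}e_U)f(g)$ maps $I(-s,\pi)$ to $I(-s-j,\pi)$. If $A\ne0$ then $\cF_jA\neq0$, since $\cF_j$ contains a power of a norm.

\begin{lemma}\label{shift}
If $A\subset I(-s,\pi)$ and $s+j-d<\kappa-1$, then $T(\cF_jA)\subset\cF_j\,TA$.
\end{lemma}
\begin{proof}
Put $z=s+1-\kappa$. Then $c=\zeta(z+j)/\zeta(z)$ is a non-zero multiple of $z(z+d)\cdots(z+j-d)$, so $c\neq0$. Let $p\in\cF_j$ act on $\cS(U_1)\otimes\omega_{U_1,V}$ by multiplication. By \eqref{T},
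\[
T_{-s}(p\Phi,f)(1)=c\,T_{-s-j}(\Phi,pf)(1).
\]
Multiplication by $p$ is a polynomial in the operators $d\h(x\otimes e_V)$, $x\in U_1$. So for $h\in G(V_1)$, the operator $h^{-1}ph$ depends polynomially on $h^{-1}e_V$, with the same homogeneity as $p$. That is, $h^{-1}ph=\sum_\nu q_\nu(h^{-1}e_V)P_\nu$, with $q_\nu\in\cF_j$ and fixed operators $P_\nu$. Hence $c\,T_{-s-j}(\Phi,pf)=\sum_\nu q_\nu\,T_{-s}(P_\nu\Phi,f)$.
\end{proof}

\subsection{A Density Lemma}
Let $L\subset U_1$ be totally isotropic, and let $S_L$ be the abelian unipotent group of isometries fixing $L^\perp$ pointwise. Let $Y$ be a space of type opposite to $U$. In the mixed model of $\omega_{U_1,Y}$ on functions of $x\in\Hom(L,Y)$, the group $S_L$ acts at $x$ by a character $\psi_x$. When the dual of $S_L$ is identified with the space of forms on $L$, this character is the form pulled back by $x$. Call $x$ \emph{regular} if that form is non-degenerate. The map $x\mapsto\psi_x$ is submersive at regular points. Let $\mathcal E(L,Y)$ be the space of Schwartz functions
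\[
\eta(z)=\int\Psi(x)\psi_x(z)\,dx\qquad(z\in S_L),
\]
where $\Psi$ is smooth and compactly supported in the regular set.

For unitarisable $\pi$, Li's form on $\omega_{U,V}\otimes\pi$ is
\begin{equation}\label{li}
(\phi\otimes u,\phi'\otimes u')=\int_{G(U)}\la g\phi,\phi'\ra\la gu,u'\ra\,dg.
\end{equation}
We say that it \emph{converges} if the integral of the absolute value is bounded by continuous seminorms. It then descends to an invariant Hermitian form on $\Theta^V(\pi)$.

\begin{lemma}\label{dense}
Let $V=Y\perp\cH^a$ with $a\ge1$, and let $\dim L=\dim U+1-a$. Let $\pi$ be irreducible and unitarisable, and suppose that \eqref{li} converges. Take $B$ to be the quotient map to $\Theta^V(\pi)$. Let $f\in I(1-\kappa,\pi)$, and suppose that
\[
\eta*f:=\int_{S_L}\eta(z)\,zf\,dz\ne0
\]
for some $\eta\in\mathcal E(L,Y)$. For $L=0$ this means $f\neq0$. Then $b_f:\omega_{U_1,V}\to\Theta^V(\pi)$ has dense image.
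\end{lemma}
\begin{proof}
Suppose not. By \cite{Ho}, $\Theta^V(\pi)$ is generated by a $K$-isotypic subspace of minimal degree, which meets every proper submodule trivially. So proper submodules lie in the radical of \eqref{li}; compare \cite{He}. Hence
\begin{equation}\label{zero}
\int_{\mathrm{GL}_1N_U\bs G(U_1)}\la\lambda_U(g\phi),\phi'\ra\,\la f(g),u\ra\,dg=0
\end{equation}
for all $\phi\in\omega_{U_1,V}$, $\phi'\in\omega_{U,V}$ and $u\in\pi$. These integrals converge absolutely.

Put $W=U_1\perp-U$, and let $\mathrm{Lag}(W)$ be its manifold of maximal isotropic subspaces. For $\cL\in\mathrm{Lag}(W)$, the functionals on $\omega_{W,V}$ invariant under $\h(\cL\otimes V)$ form a line. So each $\Psi\in\omega_{W,V}$ defines a smooth section $\varphi_\Psi$ of a line bundle on $\mathrm{Lag}(W)$, the usual Siegel--Weil section. These sections multiply under orthogonal sums in $V$.

The stabiliser of $\cL_0=Fe_U\oplus U^\Delta$ in $G(U_1)$ is $\mathrm{GL}_1N_U$. On its orbit, $\varphi_{\phi\otimes\bar\phi'}$ is $\la\lambda_U(g\phi),\phi'\ra$. Finitely many such sections have no common zero. So the absolute convergence of \eqref{zero} shows that $\la f(g),u\ra$ defines a distribution section $\cK$ of the dual bundle, and $\cK$ annihilates every $\varphi_\Psi$. We show that $\eta*\cK=0$ for every $\cK$ with this property. As $u$ is arbitrary, this contradicts $\eta*f\ne0$.

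The annihilator of the $\varphi_\Psi$ is weakly closed and $G(W)$-stable. Convolving with test functions on $G(W)$, we may assume that $\cK$ is smooth. Take $\Psi=\Psi_1\otimes\Psi_2$ with $\Psi_1\in\omega_{W,Y}$ and $\Psi_2\in\omega_{W,\cH^a}=\cS(W^a)$. Then $\varphi_{\Psi_2}(\cL)=\int_{\cL^a}\Psi_2$. For $\Psi_2$ supported on linearly independent tuples, we obtain
\[
0=\int\varphi_{\Psi_1}\varphi_{\Psi_2}\cK=\int_{y}\Psi_2(y)\int_{\cL\supset\mathrm{Span}(y)}\varphi_{\Psi_1}(\cL)\,\cK(\cL),
\]
where $y$ runs over the bases of isotropic $a$-dimensional subspaces. The inner integral is continuous in $y$, so it vanishes for every $y$.

Let $\cL_1\in\mathrm{Lag}(W)$ satisfy $\cL_1\cap L=0$. Such $\cL_1$ are dense because $a\ge1$. Take $\mathrm{Span}(y)=\cL'=\cL_1\cap L^\perp$. The inner integral is then over $\mathrm{Lag}(W')$, where
\[
W'=\cL'^\perp/\cL'=L\oplus\cL_1/\cL',
\]
and $S_L$ fixes $\cL'$ pointwise. The restrictions of the $\varphi_{\Psi_1}$ are all the sections $\varphi_{\Psi'}$ with $\Psi'\in\omega_{W',Y}=\cS(\Hom(L,Y))$.

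Take for $\Psi'$ the function defining $\eta$. If $\cL\cap L\ne0$, then $\varphi_{\Psi'}(\cL)$ is an integral over maps $x$ vanishing on $\cL\cap L$, so it is zero. The remaining $\cL$ are the $z^{-1}\cL_1$ with $z\in S_L$, and there $\varphi_{\Psi'}$ is $\eta(z)$ up to a constant. So the vanishing of the inner integral says that $(\eta*\cK)(\cL_1)=0$. By density, $\eta*\cK=0$.
\end{proof}

\subsection{Transfer of Theta Submodules}
Let $\pi,\sigma$ be irreducible. Let $T$ be attached to a non-zero $B:\omega_{U,V}\otimes\pi\to\sigma\otimes\eps'$ and multiplied by $\eps'$. Let $R\subset I(-s,\pi)$ be a theta submodule from $Z$, with data $b$ and $\eps$, so that $s=\kappa(Z,U)$. Assume that $\chi_Z=\chi_V$, that
\[
\tilde V=V\perp Z\ \text{ has Witt index}>\dim U,
\]
and that $j=\kappa(U,V)-1-s\ge0$. The map $\phi_1\otimes\phi_2\mapsto B(\phi_1,b(\phi_2))$ induces a non-zero $G(V)$-map
\[
q:\tilde\sigma:=\Theta^{\tilde V}(\eps)\otimes\eps'\longrightarrow\sigma.
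\]
We regard the character $\eps$ of $G(U_1)$ as an element of $I(-\rho_U,\eps)$. Note that $1-\kappa(U,\tilde V)=-\rho_U-j$.

\begin{lemma}\label{even}
If $j\in d\Z$, then $T(\cF_jR)\neq0$.
\end{lemma}
\begin{proof}
Choose $p\in\cF_j$ with $p\eps\neq0$. By Lemma~\ref{conv}(1), Lemma~\ref{dense} applies to $(U,\tilde V,\eps)$ with $L=0$. So $b_{p\eps}$ has dense image, and $q(b_{p\eps}(\phi_1\otimes\phi_2))\ne0$ for some $\phi_1\in\omega_{U_1,V}$ and $\phi_2\in\omega_{U_1,Z}$. This vector is $b_{pf_{\phi_2}}(\phi_1)$. Now use \eqref{bf}.
\end{proof}

When $F=\R$ and $j$ is odd, we need to pass through two lifts at once.

\begin{lemma}\label{odd}
Let $F=\R$ and let $j$ be odd. Let $T'$ be attached to a non-zero map $B':\omega_{V,U'}\otimes\sigma\to\tau$, where $\chi_{U'}=\chi_U$ and $U'\perp U$ has Witt index at least $\dim V$. Suppose that $j'=\kappa(V,U')-1-s$ is even and greater than $j$. Then $T'(\cF_{j'}\,TR)\ne0$.
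\end{lemma}
\begin{proof}
\emph{Step 1: enlarging $V$.} We use \cite[Thm.~A]{LM} and \cite{Li}. If $W$ has Witt index at least $\dim U$, then $\Theta^W(\eps)$ is irreducible and unitarisable, with inner product \eqref{li}, unless $W$ is split quadratic of dimension $2\dim U$. This applies to $(U,\tilde V)$ and to $(U_1,\tilde V_1)$. The exception does not occur, since $\dim\tilde V=2j+4\rho_U$.

Let $\tilde T$ be the map \eqref{T} for $(U,\tilde V)$ and the quotient map to $\Theta^{\tilde V}(\eps)$, multiplied by $\eps'$. Since $\zeta(-j)\ne\infty$, Prop.~\ref{transfer}(2) shows that $\Psi\mapsto\tilde T(\Psi,\eps)$ is non-zero. It therefore induces an injection of the irreducible lift $\Theta^{\tilde V_1}(\eps)$ from $G(U_1)$ into $I(-\rho_U,\tilde\sigma)$. Call the image $\tilde\Sigma$.

For a $\tilde\sigma$-valued function $\tilde f$ on $G(\tilde V_1)$, put $\operatorname{res}\tilde f=q\circ\tilde f|_{G(V_1)}$. If $\Phi\in\omega_{U_1,V_1}$ and $\phi\in\omega_{U_1,Z}$, then $(\Phi\otimes\phi)^\circ=\Phi^\circ\otimes\lambda_U(\phi)$. So $\operatorname{res}\tilde T(\Phi\otimes\phi,\eps)=T(\Phi,f_\phi)$, and
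\begin{equation}\label{res}
\operatorname{res}(\cF_{j'}\tilde\Sigma)\subset\cF_{j'}\,TR.
\end{equation}

\emph{Step 2: density for the enlarged pair.} Put $\tilde U'=U'\perp\cH^{\dim Z}$. Then $1-\kappa(\tilde V,\tilde U')=-\rho_U-j'$. The Witt index of $\tilde U'\perp U$ is at least $\dim\tilde V$. By Witt cancellation,
\[
\tilde U'=Y\perp\cH^a,\qquad a=\dim\tilde V-\dim U-1\ge1,\qquad Y\supset-U_1.
\]
Choose a totally isotropic $L\subset\tilde V_1$ of dimension $\dim U_1$, and a linear isomorphism $x_0:L\to U_1$. In the mixed model of $\omega_{U_1,\tilde V_1}$ attached to $L$, put
\[
\mu(\Psi)=\int_{G(U_1)}\eps(g)\,\ell((g\Psi)(x_0))\,dg,
\]
where $\ell$ is a non-zero continuous functional on the space of values. The orbit of $x_0$ is closed and free, so $\mu$ converges and is non-zero. It factors through $\Theta^{\tilde V_1}(\eps)\cong\tilde\Sigma$ and transforms under $S_L$ by $\psi_{x_0}$.

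As $-U_1\subset Y$, we have $\psi_{x_0}^{-1}=\psi_x$ for a regular $x\in\Hom(L,Y)$. So there is $\eta\in\mathcal E(L,Y)$ with $\int\eta\,\psi_{x_0}\ne0$. Then $\eta*f\ne0$ for any $f\in\tilde\Sigma$ with $\mu(f)\ne0$. Let $p=\la\cdot,l\ra^{j'}$ with $0\ne l\in L$. This element of $\cF_{j'}$ is $S_L$-invariant, and it is non-zero on a dense set of isotropic vectors. So $\tilde f=pf$ satisfies $\eta*\tilde f\ne0$.

We have $\kappa(\tilde V,\tilde U')-\kappa(U,\tilde V)=j'-j>0$. By Lemma~\ref{conv}(2), Li's form for $(\tilde V,\tilde U',\tilde\sigma)$ converges. By Lemma~\ref{dense}, $b_{\tilde f}$ has dense image in $\Theta^{\tilde U'}(\tilde\sigma)$.

\emph{Step 3: returning to $(V,U')$.} Write
\[
\omega_{\tilde V,\tilde U'}=\cS(\Hom(Z,\tilde V))\otimes\omega_{V,U'}\otimes\omega_{Z,U'}.
\]
Evaluate the first factor at the inclusion $\iota:Z\to\tilde V$, and apply a fixed non-zero continuous functional to the last factor. This gives a $G(V)$-equivariant surjection $\ev:\omega_{\tilde V,\tilde U'}\to\omega_{V,U'}$. Define $\ev:\omega_{\tilde V_1,\tilde U'}\to\omega_{V_1,U'}$ in the same way. Put
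\[
\beta(\phi\otimes u)=\int_{G(V)\bs G(\tilde V)}B'(\ev(g\phi),q(gu))\,dg.
\]
The domain of integration is the closed orbit of $\iota$. Each point $x$ of this orbit is $g^{-1}\iota$ for some $g$ with $\|g\|$ polynomially bounded in $\|x\|$. So the integral converges, by Schwartz decay. Taking $\phi$ supported near $\iota$ shows that $\beta$ is a non-zero map $\Theta^{\tilde U'}(\tilde\sigma)\to\tau$.

On the first factor, $\lambda_{\tilde V}$ is integration along $\Hom(Z,\R e_V)$. Moreover $\iota+\Hom(Z,\R e_V)$ is the $N_{\tilde V}$-orbit of $\iota$, and the stabiliser is $N_V$. Hence
\[
\ev(\lambda_{\tilde V}\phi)\doteq\int_{N_V\bs N_{\tilde V}}\lambda_V(\ev(n\phi))\,dn.
\]
Now integrate $B'(\lambda_V\ev(g\phi),q\tilde f(g))$ over $Q_V\bs G(\tilde V_1)$ in stages, once through $Q_{\tilde V}$ and once through $G(V_1)$. We get
\[
\beta(b_{\tilde f}(\phi))\doteq\int_{G(V_1)\bs G(\tilde V_1)}b'_{\operatorname{res}(g\tilde f)}(\ev(g\phi))\,dg,
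\]
where $b'$ is the map \eqref{bf} for $B'$. The double integral converges absolutely for the same reason as $\beta$.

By Step 2, the left side is non-zero for some $\phi$. So $b'_{\operatorname{res}(g\tilde f)}\ne0$ for some $g$. Since $g\tilde f\in\cF_{j'}\tilde\Sigma$, the lemma follows from \eqref{res} and \eqref{bf}.
\end{proof}

\subsection{Completion of the Proof of Proposition \ref{survive}}
Localise the descent at an archimedean place. We prove the following statement by induction on $i$.

\medskip\noindent
\emph{Let $R\subset I(-s,\sigma_i)$ be a theta submodule from $Z$. If $i>0$, assume that $s\le s_{i-1}-1$ and that $\X{i-1}\perp Z$ has Witt index greater than $\dim\X i$. Then $T^0\cdots T^{i-1}R\ne0$.}
\medskip

For $Z=\X{i+1}$ this gives Prop.~\ref{survive}(2). For $i=0$ there is nothing to prove. Let $i>0$ and put $j=s_{i-1}-1-s$. We note that, by \eqref{D}, a theta submodule of $I(1-s_k,\sigma_k)$ from $\X{k+1}_1$ always satisfies the hypotheses for the index $k$.

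\emph{Case 1: $j\in d\Z$.} By Lemma~\ref{even} and \eqref{bf}, $T^{i-1}(\cF_jR)$ contains a theta submodule from $\X i_1$. By induction, $T^0\cdots T^{i-1}(\cF_jR)\neq0$. By Lemma~\ref{shift}, this space lies in $\cF_j\,T^0\cdots T^{i-1}R$, which proves the statement.

In the remaining cases $F=\R$ and $j$ is odd. Then $T^{i-1}R\ne0$ by Prop.~\ref{transfer}(2), so we may assume that $i\ge2$.

\emph{Case 2: $s_{i-2}-s_{i-1}$ is odd.} Then $j'=s_{i-2}-1-s$ is even. By \eqref{D}, Lemma~\ref{odd} applies. So $T^{i-2}(\cF_{j'}T^{i-1}R)$ contains a theta submodule from $\X{i-1}_1$. We conclude by induction and Lemma~\ref{shift}, as in Case 1.

\emph{Case 3: $s_{i-2}-s_{i-1}$ is even.} Then $D_{i-1}$ is a non-zero symplectic space, or a quadratic space of trivial discriminant and dimension $\equiv2\pmod4$. In either case it is isotropic over $\R$. The space $\cF_{j+1}R$ is non-zero and lies in $I(-s_{i-1},\sigma_i)$, where the parameter in \eqref{T} is $z=1$. So $T^{i-1}(\cF_{j+1}R)$ is a submodule of $R_{i-1}$, and it is non-zero by Prop.~\ref{transfer}(2). By Lemma~\ref{top}, it equals $R_{i-1}$ and is a theta submodule from $\X i$. As $D_{i-1}$ is isotropic, the induction hypothesis gives $T^0\cdots T^{i-1}(\cF_{j+1}R)\neq0$. Lemma~\ref{shift} applies because $s+(j+1)-2<s_{i-1}-1$, and it completes the proof. \qed

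\section{On Convergence of Li's Integrals}\label{s6}

\begin{lemma}\label{conv}
Let $F$ be archimedean and $\dim V\ge2\dim U+2$.
\begin{enumerate}
\item The matrix coefficients of $\omega_{U,V}$ are integrable over $G(U)$.
\item If also $\kappa(V,U')\ge\kappa(U,V)$, then the matrix coefficients of $\omega_{U,V}\otimes\omega_{V,U'}$ are integrable over $G(U)\times G(V)$.
\end{enumerate}
In both cases the integrals are bounded by continuous seminorms.
\end{lemma}
\begin{proof}
Put $m=\dim V$ and $n=\dim U$. In the Cartan decomposition, let $\alpha_1,\dots,\alpha_m$ and $\beta_1,\dots,\beta_n$ be the logarithms of the normalised absolute values of the eigenvalues on $V$ and on $U$. Both multisets are symmetric about $0$. By the standard estimate for the Weil representation (see \cite{Li}), a coefficient in (2) is at most a product of seminorms times
\[
\exp\Bigl(-\tfrac14\sum_{i,k}|\alpha_i-\beta_k|-\tfrac14\dim U'\sum_i|\alpha_i|\Bigr).
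\]
The Haar density of $G(V)$ is at most a constant times
\[
\exp\Bigl(\tfrac14\sum_{i,k}|\alpha_i-\alpha_k|\pm\tfrac12\sum_i|\alpha_i|\Bigr),
\]
with the upper sign when $V$ is symplectic. The same holds for $G(U)$ with the opposite sign.

For $x>0$, let $A=\#\{i:\alpha_i>x\}$ and $B=\#\{k:\beta_k>x\}$. Then
\[
\sum_{i,k}|\alpha_i-\beta_k|=2\int_0^\infty\bigl(A(n-B)+B(m-A)\bigr)\,dx,
\]
and the other sums are expressed in the same way. The total exponent is therefore
\[
-\int_0^\infty\Bigl(A^2-AB+B^2+A\bigl(\kappa(V,U')-\kappa(U,V)\bigr)+B\bigl(\tfrac m2-n\pm1\bigr)\Bigr)dx.
\]
The linear terms are non-negative by hypothesis, and $A^2-AB+B^2\ge\frac12(A+B)$. So the exponent is at most $-\frac14(\sum|\alpha_i|+\sum|\beta_k|)$. This proves (2). Taking $\alpha=0$ proves (1).
\end{proof}

\end{document}
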